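\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\Av}{\mathbb A}
\newcommand{\dG}{d\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ls}{\operatorname{Limsup}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}
\title{Vlasov--Boltzmann Dynamics for the Nelson Model with Fermions}
\author{Claude}
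\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study $N$ fermions in a plane, coupled in the semiclassical mean-field scaling to a massless quantized scalar field in three dimensions. The ultraviolet cutoff is of the order of the Fermi momentum, and the short-wave coupling vanishes for bosons that travel along the plane. We show that the field does not become entirely classical as $N\to\infty$. Its long waves produce a self-consistent Vlasov force, while its short waves produce an irreversible, nonlinear collision term with Pauli blocking. The result holds for all times, with no semiclassical or product structure assumed of the initial state. Every limit point of the dynamics is a superposition of weak solutions of the resulting Vlasov--Boltzmann--wave system. If the long-wave coupling has a fixed cutoff and the limiting initial distribution has bounded variation, the solution is unique and the whole sequence converges.
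\end{abstract}

\noindent\textbf{MSC class:} 35Q20, 35Q83, 81T10, 82C10, 82C40

\section{Introduction}

A quantized field acts on a Fermi gas in two ways. It exerts a mean force, as a classical wave would, and it scatters single particles by exchanging quanta with them. The transport theory of electrons in solids combines both effects in a Boltzmann equation with a self-consistent force and with Pauli factors in the collision term \cite{MRS}. This article derives such an equation from a Hamiltonian.

The first effect is well understood. The Vlasov and Hartree--Fock equations were derived for pair potentials in \cite{NS,Sp,BPS}. Leopold and Petrat \cite{LP} treated fermions that interact through the Nelson field, and Leopold \cite{Le} treated the Pauli--Fierz model. In these two works the ultraviolet cutoff is essentially fixed, the field becomes classical, and there are no collisions.

Much less is known about the second effect. Erd\H os \cite{Er} derived the linear Boltzmann equation for one electron coupled to phonons. For a homogeneous Fermi gas in a random potential the collision term is again linear \cite{CS,CR}. The results on nonlinear quantum Boltzmann equations in \cite{Hu,HL,ESY,BCEP,CH} are perturbative or conditional. C\'ardenas and Chen \cite{CC} identify the collision operator as a small correction to the dynamics, and Madsen, Nam, Spohn and Tran \cite{MNST} study time correlations in equilibrium. We are not aware of an earlier derivation, from many-fermion Hamiltonian dynamics, of an equation in which a self-consistent force and a Pauli-blocked collision term both act at leading order.

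We use the scaling of \cite{LP}, in which the coupling constant is $N^{-1/2}$ and Planck's constant $\e$ is the mean particle distance. If the cutoff is raised to the Fermi momentum $\e^{-1}$, the golden rule predicts that a fast fermion emits bosons at a rate of order $(N\e^2)^{-1}$. For fermions in $\R^3$ this rate is $N^{-1/3}$. For fermions in a plane it is of order one, so that the mean-field limit is at the same time a kinetic limit. This is the geometry of a two-dimensional electron gas inside a crystal.

We therefore set $\e=N^{-1/2}$ and work on $L^2_{\rm as}(\R^{2N})\otimes\mathcal F_s$, where $\mathcal F_s$ is the bosonic Fock space over $L^2(\R^3)$. Wave vectors are written $k=(q,k_3)$ with $q\in\R^2$. The state evolves by
\begin{equation}\label{schr}
i\e\partial_t\Psi_t=\Big(H_N^0+\e^{3/2}\sum_{j=1}^N\Phi(x_j)\Big)\Psi_t,\qquad
H_N^0=-\frac{\e^2}{2}\sum_{j=1}^N\Delta_j+\e\int dk\,|k|\,a^*(k)a(k),
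\end{equation}
with $\Phi(x)=\int dk\,\eta_N(k)\big(e^{iq\cdot x}a(k)+e^{-iq\cdot x}a^*(k)\big)$. The coupling $\e^{3/2}=N^{-1/2}\e^{1/2}$ is that of \cite{LP} when particle and wave speeds scale alike. The form factor is
\begin{equation}
\eta_N(k)=\frac{(2\pi)^{-3/2}}{\sqrt{2|k|}}\Big(\chi_0(k)+\gamma(k/|k|)\,\chi_1(\e|k|)\Big).
\end{equation}
Here $\chi_0$ is bounded and measurable with compact support, $\chi_1\in C_c^\infty([0,\infty))$, and $\gamma\in C^\infty(S^2)$ vanishes on the equator $\{k_3=0\}$. All three functions are real. The Hamiltonian is self-adjoint on $\mathcal D(H_N^0)$ by the Kato--Rellich theorem. Three cases are of interest.
\begin{enumerate}
\item For $\chi_1=0$ and $\chi_0=1_{|k|\le\Lambda}$ we have the planar version of the model of \cite{LP}.
\item For $\chi_0=0$ and $\chi_1(0)=1$ the coupling is homogeneous of degree $-1/2$ up to a cutoff of order $N^{1/2}$. The piezoelectric coupling to acoustic phonons, with $\gamma(n)\propto n_1n_2n_3$, has this form.
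\item For $\chi_1(0)=0$ a short-wave coupling is added to the first case. A coupling of deformation type corresponds to $\chi_1(r)\sim r$ for small $r$.
\end{enumerate}

Let $\eta_\infty=\lim_N\eta_N$ and $\eta_1(k)=(2\pi)^{-3/2}(2|k|)^{-1/2}\gamma(k/|k|)\chi_1(|k|)$. The effective equations for an occupation number $0\le f_t(x,v)\le1$ on $\R^4$ and a mode function $\alpha_t(k)$ are
\begin{equation}\label{eff}
\left\{\begin{aligned}
\partial_tf+v\cdot\nabla_xf-\nabla U_\alpha\cdot\nabla_vf&=Q(f),\\
i\partial_t\alpha(k)&=|k|\alpha(k)+\eta_\infty(k)\int dx\,e^{-iq\cdot x}\rho_f(x),\\
\nabla U_\alpha(x)&=2\Re\int dk\,iq\,\eta_\infty(k)e^{iq\cdot x}\alpha(k),
\end{aligned}\right.
\end{equation}
where $\rho_f=(2\pi)^{-2}\int dv\,f$ and
\begin{align}
Q(f)(v)&=\int dv'\,\Big[\sigma(v',v)f(v')\big(1-f(v)\big)-\sigma(v,v')f(v)\big(1-f(v')\big)\Big],\\
\sigma(v,v')&=S\Big(v-v',\tfrac{|v|^2-|v'|^2}{2}\Big),\qquad S(q,\omega)=2\pi\int dk_3\,\eta_1(k)^2\,\delta(\omega-|k|).
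\end{align}
The function $S$ vanishes for $\omega\le|q|$. For $\omega>|q|$ and $k_3=\sqrt{\omega^2-|q|^2}$ it equals
\begin{equation}\label{Sform}
S(q,\omega)=\frac{\chi_1(\omega)^2}{8\pi^2k_3}\sum_\pm\gamma\Big(\frac q\omega,\pm\frac{k_3}\omega\Big)^2 .
\end{equation}
Thus $\sigma(v,v')\le C|v-v'|^{-1}$, and $\sigma$ vanishes for large $|v-v'|$. Only particles faster than the waves can emit, so $Q$ describes Cherenkov radiation. In the second case above, the classical field in \eqref{eff} has no ultraviolet cutoff.

\section{Main Result}

We write $(\varphi,f)=(2\pi)^{-2}\int\varphi f\,dx\,dv$. For $\varphi\in\cS(\R^4)$ and $\beta\in C_c^\infty(\R^3\setminus\{0\})$ we consider the observables
\begin{equation}
X_\varphi=\frac1N\sum_{j=1}^N\varphi^{\rm w}(x_j,-i\e\nabla_j),\qquad Y_\beta=\e^{3/2}\big(a(\beta)+a^*(\beta)\big),
\end{equation}
where $\varphi^{\rm w}$ is the Weyl quantization. Their classical counterparts are $(\varphi,f)$ and $2\Re\langle\beta,\alpha\rangle$.

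If $|k|^{1/2}\alpha\in L^2$, then $\nabla U_\alpha$ is a tempered distribution, because $\int dk_3\,|q|^2\eta_\infty^2/|k|\le C|q|$.

\begin{definition}
A weak solution of \eqref{eff} on $[0,T]$ is a family $(f_t,\alpha_t)$ with $0\le f_t\le1$, $(1,f_t)\le1$ and $\alpha_t\in L^2_{\rm loc}(\R^3\setminus\{0\})$ such that $(\varphi,f_t)$ and $\langle\beta,\alpha_t\rangle$ are continuous in $t$ for compactly supported test functions,
\[
\int_0^Tdt\,\Big[(|v|^2,f_t)+\||k|^{1/2}\alpha_t\|_2^2+\|\nabla U_{\alpha_t}\|_2^2\Big]<\infty,
\]
and \eqref{eff} holds in the sense of distributions.
\end{definition}

\begin{assumption}\label{ass}
The normalized initial states $\Psi_0=\Psi_{N,0}$ satisfy $\langle\Psi_0,H_N^0\Psi_0\rangle\le CN$ and, for every $\delta>0$,
\begin{equation}\label{nohard}
\lim_{N\to\infty}\frac\e N\int_{|k|\ge\delta/\e}dk\,|k|\,\|a(k)\Psi_0\|^2=0 .
\end{equation}
\end{assumption}

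Condition \eqref{nohard} says that bosons with momenta comparable to the Fermi momentum initially carry a negligible part of the energy. Our main results are the following.

\begin{theorem}\label{thm1}
Let Assumption~\ref{ass} hold, let $\Psi_t$ solve \eqref{schr}, and let $T>0$. Every subsequence of $N$ has a further subsequence for which there is a probability measure $\mathbf P$ on the weak solutions of \eqref{eff} on $[0,T]$ with
\begin{equation}\label{conv}
\lim_{N\to\infty}\big\langle\Psi_t,e^{i(X_\varphi+Y_\beta)}\Psi_t\big\rangle=\int d\mathbf P\;e^{i(\varphi,f_t)+2i\Re\langle\beta,\alpha_t\rangle}
\end{equation}
for all $t\in[0,T]$, all real $\varphi\in\cS(\R^4)$ and all $\beta\in C_c^\infty(\R^3\setminus\{0\})$.
\end{theorem}

\begin{theorem}\label{thm2}
Assume in addition that $\chi_1(0)=0$ and that, for all such $\varphi$ and $\beta$,
\begin{equation}\label{init}
\big\langle\Psi_0,e^{i(X_\varphi+Y_\beta)}\Psi_0\big\rangle\to e^{i(\varphi,f_0)+2i\Re\langle\beta,\alpha_0\rangle},
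\end{equation}
with $f_0\in BV(\R^4)$ and $|k|^{1/2}\alpha_0\in L^2$. Then \eqref{eff} has exactly one global weak solution with initial datum $(f_0,\alpha_0)$. For every $t\ge0$, \eqref{conv} holds along the whole sequence, with $\mathbf P$ the point mass at this solution. In particular,
\begin{equation}
\lim_{N\to\infty}\langle\Psi_t,X_{\varphi_1}\cdots X_{\varphi_n}\Psi_t\rangle=\prod_{i=1}^n(\varphi_i,f_t)\qquad\text{for all }n\text{ and }\varphi_1,\dots,\varphi_n\in\cS(\R^4).
\end{equation}
\end{theorem}

Both theorems are proved in Section~\ref{sec:proof}.

\begin{remark}
Let $\Psi_0$ be the product of a Slater determinant with kinetic energy $O(N)$ and the coherent state $W(\e^{-3/2}\alpha_0)\Omega$, where $(1+|k|)^{1/2}\alpha_0\in L^2$. Then Assumption~\ref{ass} holds. The variance of $X_\varphi$ is $O(N^{-1})$, so \eqref{init} holds as soon as the Wigner functions converge weakly to $f_0$. The commutator bounds assumed in \cite{BPS,LP,Le} are not needed.
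\end{remark}

\begin{remark}
The collision term cannot be dropped. Suppose that \eqref{init} holds with an indicator function $f_0$ such that $\int\sigma(v,v')f_0(x,v)(1-f_0(x,v'))>0$. Then $Q(f_0)\ne0$. Weak continuity and $0\le f_t\le1$ imply $f_t\to f_0$, and hence $Q(f_t)\to Q(f_0)$, in $L^1_{\rm loc}$ as $t\to0$. Therefore $\mathbf P$-almost no solution satisfies the collisionless equations. So the approximation by a classical field fails at leading order, on arbitrarily short time intervals.
\end{remark}

\begin{remark}
The results have three limitations. For $\chi_1(0)\neq0$ we control the force only in $L^2$ and do not know whether weak solutions are unique, so we obtain convergence only along subsequences. The vanishing of $\gamma$ on the equator is used in an essential way: it makes the emitted bosons leave the gas quickly, and an isotropic short-wave coupling is not covered. Finally, the proof gives no rate of convergence.
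\end{remark}

\begin{remark}
The division of the proof into a local and an intermediate scale follows the one-block and two-block estimates of \cite{GPV}. Integrable field correlations play the same role as in \cite{Da}. Lemma~\ref{lem:mid} is a many-body form of velocity averaging \cite{GLPS}; for one-body quantum versions see \cite{GM}. Approach to quasi-free states under free dynamics was proved for clustering states in \cite{LR,Gl}. Lemma~\ref{lem:wick} needs no clustering, and estimates a cubic operator by its anticommutator as in \cite{Ch}. The passage through a Liouville equation for limiting measures is taken from \cite{AF,AL}.
\end{remark}

\section{Structure of the Proof}

Collisions destroy the Slater structure within times of order one, so we cannot compare $\Psi_t$ with a product state as in \cite{LP}. We show instead that the fast free motion imposes Wick's rule locally, on average in time, whatever the initial state is.

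By approximation in the form norm we may assume $\Psi_0\in\mathcal D(H_N^0)$. We pass to the microscopic variable $y=x/\e$ and measure wave vectors in units of $\e^{-1}$. Then $\Psi_t=e^{-itH/\e}\Psi_0$, where $H=H_e+H_f+H_I$ and
\begin{gather*}
H_e=\dG(h),\qquad h=\tfrac12p^2,\qquad p=-i\nabla_y,\qquad H_f=\int dk\,|k|a^*(k)a(k),\\
H_I=\sqrt\e\int dk\,g(k)\big(\hat\rho(q)^*a(k)+\hat\rho(q)a^*(k)\big),\qquad\hat\rho(q)=\sum_je^{-iq\cdot y_j},
\end{gather*}
with $g(k)=(2\pi)^{-3/2}(2|k|)^{-1/2}\chi_0(k/\e)+\eta_1(k)$. We fix $\kappa$ and $\Lambda$ such that $g=0$ for $|k|>\kappa$ and $\chi_0=0$ for $|k|>\Lambda$. Formulas containing $\eta_N$, $\alpha$ or $\beta$ continue to refer to the original variables.

\begin{definition}
Let $\cS$ be the class of operators on $L^2(\R^2)$ with Schwartz kernel. We identify $b\in\cS$ with its Weyl symbol $b(y,v)$ and set
\[
b^\flat(v)=\int dy\,b(y,v),\qquad B_b(y)=\dG\big(e^{-iy\cdot p}\,b\,e^{iy\cdot p}\big),\qquad\hat B_b(q)=\int dy\,e^{-iq\cdot y}B_b(y).
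\]
We use $B_b(y)$ for other bounded operators $b$ as well. The annihilation part of the gradient of the macroscopic potential is
\[
E(y)=\e^{-1/2}\int dq\,iq\,e^{iq\cdot y}A(q),\qquad A(q)=\int dk_3\,g(k)a(k).
\]
\end{definition}

We denote the fermionic annihilation operators by $c(u)$. Translations and the free evolution act on the CAR algebra $\mathfrak A$ over $L^2(\R^2)$ by automorphisms $\tau_y$ and $\vartheta_s$, and we write $B(y)=\tau_y(B)$. Thus $B_b=B_b(0)$ satisfies $\vartheta_s(B_b)=B_{b(s)}$, where $b(s)=e^{ish}be^{-ish}$.

The Pauli principle gives $\|\dG(b)\|\le\|b\|_{\Tr}$. For $O=\varphi^{\rm w}(\e y,p)$ the semiclassical calculus gives $\|O\|\le C$, $\|O\|_{\Tr}\le C\e^{-2}$ and $\|(1+p^2)O\|_\HS\le C\e^{-1}$, and a commutator of two such operators has trace norm at most $C\e^{-1}$. Hence $\|X_\varphi\|\le C$ and $\|[X_\varphi,X_{\varphi'}]\|\le C\e^3$, with constants controlled by Schwartz seminorms. For $\zeta\in\cS(\R^2)$ we also have
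\begin{equation}\label{XB}
\e^2\int dy\,\zeta(\e y)B_b(y)=X_{\varphi_\e},\qquad\varphi_\e=\zeta\otimes b^\flat+O(\e)\ \text{ in }\cS(\R^4).
\end{equation}

The proof proceeds in three steps.
\begin{itemize}
\item[A)] In Section~\ref{sec:apriori} we bound the energy and the force uniformly in $N$ and construct the limiting distribution $P_t$ of $(f,\alpha)$ at each time.
\item[B)] In Section~\ref{sec:local} we show that the gas has no structure at wavelengths between the microscopic and the macroscopic scale, and that products of local observables factorize.
\item[C)] In Section~\ref{sec:der} we split the force into long, intermediate and short waves. These give the Vlasov term, zero and the collision term. The result is a Liouville equation for $P_t$, from which the theorems follow.
\end{itemize}

\begin{notation}
Constants $C$ do not depend on $N$, and $\|\cdot\|_*$ is a Schwartz seminorm; both may change between lines. We write $\langle\cdot\rangle_t$ for the expectation in $\Psi_t$ and
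\[
\tn u^2=\e^2\int_0^Tdt\int dy\,\|u(t,y)\|^2 .
\]
We fix a radial $m\in C_c^\infty(\R^2;[0,1])$ with $m=1$ on $|q|\le1$ and $m=0$ on $|q|\ge2$. The Fourier multiplier $m(q/\lambda)$ in the variable $y$ is called $\Pi_\lambda$. Finally, $\Ls$ stands for $\limsup_{R\to\infty,\,\delta\to0}\limsup_{N\to\infty}$.
\end{notation}

\section{A Priori Estimates}\label{sec:apriori}

\subsection{Density, energy and force}

\begin{lemma}\label{lem:L2}
For all $b\in\cS$, $\delta>0$ and normalized $N$-fermion states $u$,
\begin{align}
\e^2\int dy\,\|B_b(y)u\|^2&\le\|b\|_*^2,\label{L2a}\\
\e^2\int_{|q|\le2\delta}dq\,\|\hat B_b(q)u\|^2&\le\|b^\flat\|_*^2+\delta^2\|b\|_*^2,\label{L2b}\\
\int_{|q|\le\kappa}dq\,\|\hat\rho(q)u\|^2&\le C\langle u,(N+H_e)u\rangle.\label{LT}
\end{align}
\end{lemma}

\begin{proof}
For $b=|u_1\rangle\langle u_2|$ we have $\|B_b(y)u\|\le\|u_1\|\,\|\tau_y(c(u_2))u\|$ and $\int dy\,\|\tau_y(c(u_2))u\|^2\le C\|\hat u_2\|_\infty^2N$. An expansion of $b$ in Hermite functions gives \eqref{L2a}. For \eqref{L2b} we write $b=\theta\otimes b^\flat+\nabla_y\cdot b'$, where $\theta$ is a fixed Schwartz function of integral one and $b'$ depends continuously on $b$ in $\cS$. The second summand contributes $-iq\cdot\hat B_{b'}(q)$, and we apply \eqref{L2a} to both.

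Let $n_c$ be the number of particles in the unit square $c$ of a tiling of $\R^2$. By the Plancherel and Young inequalities, $\int_{|q|\le\kappa}|\hat\rho(q)|^2\le C\sum_cn_c^2$. The $j$-th Neumann eigenvalue of a unit square is at least $(j-1)/C$. Neumann bracketing and antisymmetry therefore give $\sum_cn_c^2\le C(N+H_e)$, as in \cite{DL}.
\end{proof}

\begin{lemma}\label{lem:force}
We have $\langle H_e+H_f\rangle_t\le CN$ for all $t$, and $\tn{E\Psi}\le C$.
\end{lemma}

\begin{proof}
Since $\int dk_3\,g^2/|k|\le C/|q|$, the Cauchy--Schwarz inequality gives
\[
\pm H_I\le\tfrac14H_f+C\e\int_{|q|\le\kappa}dq\,\frac{|\hat\rho(q)|^2}{|q|}\le\tfrac14H_f+CMN+\frac CM(N+H_e).
\]
Here we used $|\hat\rho|\le N$ for $|q|\le M\e$ and \eqref{LT} for $|q|>M\e$. Choosing $M$ large, we obtain the first claim from energy conservation.

By Plancherel, $\tn{E\Psi}^2=C\e\int_0^Tdt\int dq\,|q|^2\|A(q)\Psi_t\|^2$. The region $|q|\le\e\Lambda$ contributes at most $C\e^2\Lambda\int_0^T\langle H_f\rangle_t\,dt\le C$. For $|q|>\e\Lambda$ we have $g=\eta_1$, and the Heisenberg equation for $a(k)$ gives
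\begin{equation}\label{pull}
A(q)\Psi_t=e^{-itH/\e}\int dk_3\,\eta_1(k)e^{-it|k|/\e}a(k)\Psi_0-i\sqrt\e\int_0^{t/\e}ds\,K(q,s)\,e^{-isH}\hat\rho(q)\Psi_{t-\e s},
\end{equation}
with $K(q,s)=\int dk_3\,\eta_1^2e^{-is|k|}$.

In the first term we change variables from $k_3$ to $|k|$, separately for both signs of $k_3$, and use Plancherel in $t$. Since $\eta_1^2\le Ck_3^2/|k|^3$, we have $|q|^2\eta_1^2|k|/|k_3|\le C|k|$. Hence the contribution of this term, restricted to any set of $q$, is at most
\begin{equation}\label{free}
C\e^2\int dk\,|k|\,\|a(k)\Psi_0\|^2,
\end{equation}
with the integral restricted to the same set.

For the second term we claim that
\begin{equation}\label{decay}
|K(q,s)|\le C\min\big\{(s|q|)^{-1/2},(s|q|)^{-3/2}\big\}.
\end{equation}
The substitution $|k|=r|q|$ gives $K(q,s)=\int_1^\infty dr\,\mu_q(r)e^{-is|q|r}$, where
\[
\mu_q(r)=\frac{\chi_1(r|q|)^2}{2(2\pi)^3\sqrt{r^2-1}}\sum_\pm\gamma\Big(\frac{q}{r|q|},\pm\sqrt{1-r^{-2}}\Big)^2 .
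\]
Because $\gamma(n)/n_3$ is smooth, we have $|\partial_r^j\mu_q|\le C(r-1)^{1/2-j}$ for $r\le2$ and $|\partial_r^j\mu_q|\le Cr^{-1-j}$ for $r\ge2$, uniformly in $q$ and for $j\le2$. After two integrations by parts, the smooth dyadic piece $r-1\sim2^n$ is bounded by $C\min\{2^{3n/2},1\}\min\{1,(2^ns|q|)^{-2}\}$. Summing over $n\in\mathbb Z$ proves \eqref{decay}.

Thus $\int_0^\infty ds\,|q||K(q,s)|\le C$. By Young's inequality in time and \eqref{LT}, the second term of \eqref{pull} contributes at most $C\e^2N=C$.
\end{proof}

\subsection{Commutators}

Let $\theta_0$ be a real radial Schwartz function with $\int dz\,\theta_0(z)e^{iq\cdot z}=1$ for $|q|\le\kappa$. For $b\in\cS$ with integral kernel $b(y;y')$ we define the vector of operators $b^z$ by
\[
b^z(y;y')=i(y-y')\,b(y;y')\int_0^1ds\,\theta_0\big(y'+s(y-y')-z\big).
\]
The map $z\mapsto b^z$ decreases rapidly in $\cS$, and $b^z$ is self-adjoint if $b$ is. The fundamental theorem of calculus gives
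\begin{equation}\label{bz}
\int dz\,iq\,e^{iq\cdot z}\cdot b^z=i[e^{iq\cdot y},b]\quad(|q|\le\kappa),\qquad\int dz\,(b^z)^\flat=-\nabla b^\flat .
\end{equation}
With $vb$ the operator with symbol $v\,b(y,v)$, it follows that
\begin{equation}\label{comm}
i[H_e,B_b(y)]=-\nabla_y\cdot B_{vb}(y),\qquad\frac i\e[H_I,B_b(y)]=\int dz\,(E+E^*)(y+z)\cdot B_{b^z}(y).
\end{equation}

A \emph{weight} is a unitary operator $G=e^{iZ}$ with
\[
Z=\sum_{l=1}^n\e^2\int dy\,\zeta_l(\e y)B_{b_l}(y)+Y_\beta,
\]
where the $\zeta_l\in C_c^\infty(\R^2)$ are real and the $b_l\in\cS$ are self-adjoint. We put $\varphi=\sum_l\zeta_l\otimes b_l^\flat$. By \eqref{XB}, $G=e^{i(X_\varphi+Y_\beta)}+O(\e)$, and the functions $\varphi$ of this form are dense among the real Schwartz functions. The classical counterpart of $G$ is $\hat G(f,\alpha)=e^{i(\varphi,f)+2i\Re\langle\beta,\alpha\rangle}$. The Pauli bound and the canonical commutation relations give
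\begin{equation}\label{central}
\|[B_b(y),Z]\|\le C\e^2\|b\|_{\Tr},\qquad\|[E(y),Z]\|\le C\e^3,
\end{equation}
and the same bounds hold with $e^{isZ}$, $|s|\le1$, in place of $Z$.

By \eqref{XB} and \eqref{comm}, the operator $\dot Z=i\e^{-1}[H,Z]$ equals $\dot Z_0+\dot Z_1+O(\e)$, where
\begin{align*}
\dot Z_0&=X_{v\cdot\nabla_x\varphi}+Y_{i|k|\beta}+\frac1N\sum_jw_N(x_j),\qquad w_N(x)=2\Im\int dk\,\bar\beta\,\eta_Ne^{-iq\cdot x},\\
\dot Z_1&=\sum_l\e^2\int dy\,dz\,\zeta_l(\e y)\,(E+E^*)(y+z)\cdot B_{b_l^z}(y).
\end{align*}
We have $\|[\dot Z_0,Z]\|\le C\e^2$. In $\frac d{dt}\langle G\rangle_t=i\int_0^1ds\,\langle e^{isZ}\dot Ze^{i(1-s)Z}\rangle_t$ we move $E$ to the right and $E^*$ to the left, and then use \eqref{central} to collect the exponentials. This gives
\begin{equation}\label{dG}
\frac d{dt}\langle G\rangle_t=i\langle G\dot Z_0\rangle_t+i\sum_l\Big(J_l(G,t)+\overline{J_l(G^*,t)}\Big)+O(\e),
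\end{equation}
with an error measured in $L^2(0,T)$ and
\[
J_l(G,t)=\e^2\int dy\,dz\,\zeta_l(\e y)\big\langle G\,B_{b_l^z}(y)\cdot E(y+z)\big\rangle_t .
\]
By Lemma~\ref{lem:force}, we have $\|Y_\beta\Psi_t\|\le C\||k|^{-1/2}\beta\|_2+\e^{3/2}\|\beta\|_2$, and \eqref{dG} is bounded in $L^2(0,T)$.

The next lemma says that local observables evolve freely over microscopic times.

\begin{lemma}\label{lem:free}
Let $G$ be a weight, $B$ a finite product of operators $B_b$ with $b\in\cS$, and $\zeta\in C_c^\infty((0,T)\times\R^2)$. For bounded $s$ and small $\e$,
\[
\tn{\zeta(t,\e y)\big(e^{isH}GB(y)e^{-isH}-G\,\vartheta_s(B)(y)\big)\Psi_t}\le C\sqrt\e .
\]
\end{lemma}

\begin{proof}
By Duhamel's formula it suffices to bound $[H_I,B'(y)]\Psi_{t'}$ and $[H,G]B'(y)\Psi_{t'}$, where $B'=\vartheta_{s-s'}(B)$, $t'=t+\e s'$, and $s'$ lies between $0$ and $s$. The operator $E$ commutes with all fermionic operators, and $\|E^*u\|\le\|Eu\|+C\e^{-1/2}\|u\|$. By \eqref{comm}, the first vector has norm at most
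\[
C\sqrt\e+C\e\int dz\,(1+|z|)^{-3}\|E(y+z)\Psi_{t'}\|.
\]
By the formula for $\dot Z$ and \eqref{central}, the second has norm at most $C\sqrt\e+C\e^2(\int dy\,\|E(y)\Psi_{t'}\|^2)^{1/2}$. Lemma~\ref{lem:force} concludes the proof.
\end{proof}

\subsection{The limiting distribution}

For $r>0$ let $u_r$ be the normalized Gaussian of width $r$, and let $n_r(y,v)=B_{|u\rangle\langle u|}(y)$ with $u(y')=e^{iv\cdot y'}u_r(y')$. These operators are projections, and $\int dy\,dv\,n_r(y,v)=(2\pi)^2N$.

\begin{lemma}\label{lem:law}
Along a subsequence there are probability measures $P_t$, $t\in[0,T]$, on pairs $(f,\alpha)$ with $0\le f\le1$ and $(1,f)\le1$, such that $\langle G\rangle_t\to\int dP_t\,\hat G$ for all weights and all $t$. The limit is continuous in $t$. Moreover,
\begin{equation}\label{bounds}
\sup_t\int dP_t\,\big[(|v|^2,f)+\||k|^{1/2}\alpha\|_2^2\big]+\int_0^Tdt\int dP_t\,\|\nabla U_\alpha\|_2^2\le C .
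\end{equation}
The expectations of $GX_{\varphi_1}\cdots X_{\varphi_n}$, $GY_{\beta'}$ and $GX_{\varphi_1}\e^{3/2}a(\beta')$ converge to the corresponding integrals against $P_t$. In the last expression $|k|^{-1/2}\beta'\in L^2$ suffices.
\end{lemma}

\begin{proof}
By \eqref{dG} the functions $t\mapsto\langle G\rangle_t$ are equicontinuous. Up to $o(1)$, they are Lipschitz in $\|\varphi\|_*+\||k|^{-1/2}\beta\|_2$. A diagonal argument gives a limit for all $t,\varphi,\beta$. Since $e^{iZ}e^{iZ'}=e^{i(Z+Z')}+O(\e^3)$, the limit is positive definite in $(\varphi,\beta)$. By Minlos' theorem it is the Fourier transform of a probability measure $P_t$ on pairs of distributions.

The other expectations are obtained by difference quotients. The operators $X_\varphi$ are bounded, and $|\langle u,(e^{i\lambda Y}-1-i\lambda Y)u'\rangle|\le\lambda^2\|Yu\|\|Yu'\|$. We also use $2\e^{3/2}a(\beta')=Y_{\beta'}+iY_{i\beta'}$ and the energy bound.

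For $r=\e^{-1/2}$ we have $X_\varphi=(2\pi)^{-2}\e^2\int dy\,dv\,\varphi(\e y,v)n_r(y,v)+O(\e)$. Since $0\le n_r\le1$, this gives $0\le f\le1$ and $(1,f)\le1$ almost surely. With Lemma~\ref{lem:force} it also gives the bound on $(|v|^2,f)$.

Lower semicontinuity of second moments, applied to $Y_\beta^2+Y_{i\beta}^2$, yields
\begin{equation}\label{lsc}
\int dP_t\,|\langle\beta,\alpha\rangle|^2\le\liminf_N\|\e^{3/2}a(\beta)\Psi_t\|^2 .
\end{equation}
Summing over an orthonormal basis of $L^2(dk/|k|)$ bounds the field energy, and \eqref{lsc} then extends to all $\beta$ in this space. In the original variables,
\begin{equation}\label{soft}
\Pi_{\e R}E(x/\e)=\e^{3/2}a(\beta_{N,x}),\qquad\overline{\beta_{N,x}(k)}=iq\,m(q/R)\,\eta_N(k)e^{iq\cdot x}.
\end{equation}
In $L^2(dk/|k|)$, the map $x\mapsto\beta_{N,x}$ is Lipschitz uniformly in $N$ and converges uniformly to $\beta_{\infty,x}$. The function $\nabla U_\alpha^R(x)=2\Re\langle\beta_{\infty,x},\alpha\rangle$ is $\nabla U_\alpha$ multiplied by $m(q/R)$ in Fourier space. By \eqref{lsc}, Fatou's lemma and Lemma~\ref{lem:force}, $\int dt\int dP_t\,\|\nabla U_\alpha^R\|_2^2\le C$ uniformly in $R$. This completes the proof of \eqref{bounds}.
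\end{proof}

From now on all limits are taken along this subsequence.

\section{Local Structure}\label{sec:local}

\subsection{Intermediate wavelengths}

Let $\Pi=\Pi_\delta-\Pi_{\e R}$.

\begin{lemma}\label{lem:mid}
For $b\in\cS$ and $\zeta\in C_c^\infty((0,T)\times\R^2)$,
\[
\Ls\tn{\Pi B_b\Psi}=0,\qquad\Ls\tn{\Pi\big(\zeta(t,\e\,\cdot)B_b\Psi\big)}=0 .
\]
\end{lemma}

\begin{proof}
The commutator of $\Pi_\lambda$ with $\zeta(t,\e\,\cdot)$ has norm at most $C\e/\lambda$ on $L^2$. By \eqref{L2a}, the second claim therefore follows from the first.

Let $\mu(q)=(m(q/\delta)-m(q/\e R))^2$, which is supported in $\e R\le|q|\le2\delta$. For $\xi\in\R^2$ put $b_\xi(y,v)=e^{-i\xi\cdot v}b(y,v)$ and
\[
I(\xi)=\e^2\int_0^Tdt\int dq\,\mu(q)\|\hat B_{b_\xi}(q)\Psi_t\|^2 .
\]
We must show that $\Ls I(0)=0$. The Pauli principle will bound the integral of $I$ over large balls, while the free motion transports $I$ in $\xi$.

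\emph{Step 1.} We claim that
\begin{equation}\label{bessel}
\Ls\int_{|\xi|\le L+1}d\xi\,I(\xi)\le C\qquad\text{with $C$ independent of $L$.}
\end{equation}
Define $b_{\xi,r}\in\cS$ by $B_{b_{\xi,r}}(y)=(2\pi)^{-2}\int dv\,e^{-i\xi\cdot v}b^\flat(v)n_r(y,v)$. Plancherel's identity in $(y,v)$ and $n_r^2=n_r$ give
\[
\e^2\int dq\,d\xi\,\|\hat B_{b_{\xi,r}}(q)\Psi_t\|^2\le C\|b^\flat\|_\infty^2\,\e^2\int dy\,dv\,\langle n_r(y,v)\rangle_t\le C .
\]
Furthermore, $b_{\xi,r}^\flat=b_\xi^\flat*|\hat u_r|^2$ converges to $b_\xi^\flat$ in $\cS(\R^2)$ as $r\to\infty$, uniformly for $|\xi|\le L+1$. We apply \eqref{L2b} to $b_\xi-b_{\xi,r}$ and let first $\delta\to0$ and then $r\to\infty$. This proves \eqref{bessel}.

\emph{Step 2.} Let $\theta\ge0$ be smooth, of integral one, and supported in $|\xi|\le\varrho\le1$. With $\hat q=q/|q|$, the function $\Theta(\hat q,\xi)=\int_0^Lds\,(1-s/L)\theta(\xi-s\hat q)$ satisfies
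\begin{equation}\label{Theta}
\hat q\cdot\nabla_\xi\Theta=\theta(\xi)-\frac1L\int_0^Lds\,\theta(\xi-s\hat q)\ge\theta(\xi)-\frac{2\|\theta\|_\infty}L1_{|\xi|\le L+1}.
\end{equation}
Consider the operator
\[
\mathcal Y=\e^2\int dq\,d\xi\,\frac{\e\mu(q)}{|q|}\Theta(\hat q,\xi)\,\hat B_{b_\xi}(q)^*\hat B_{b_\xi}(q)
=\e^2\int d\xi\,dy\,dy'\,M_\xi(y-y')B_{b_\xi}(y)^*B_{b_\xi}(y').
\]
The part of the multiplier in the dyadic shell $|q|\sim\lambda$ has a kernel of $L^1$ norm at most $C_{L,\theta}\,\e/\lambda$. Summing over $\lambda\gtrsim\e R$ gives $\|M_\xi\|_1\le C_{L,\theta}/R$, and hence $\|\mathcal Y\|\le C_{L,\theta}/R$ by \eqref{L2a}.

By \eqref{comm} we have $i[H_e,\hat B_{b_\xi}(q)]=q\cdot\nabla_\xi\hat B_{b_\xi}(q)$. An integration by parts in $\xi$ yields
\[
\frac i\e[H_e,\mathcal Y]=-\e^2\int dq\,d\xi\,\mu(q)\,(\hat q\cdot\nabla_\xi\Theta)\,\hat B_{b_\xi}(q)^*\hat B_{b_\xi}(q).
\]
Each term of $\e^{-1}[H_I,\mathcal Y]$ contains one factor $E$ or $E^*$ and two local fermionic operators. In the expectation we let $E$ act on the right vector and $E^*$ on the left one. We bound the fermionic operator next to the other vector by \eqref{L2a}, and the remaining one in norm. Young's inequality and Lemma~\ref{lem:force} then give $\int_0^Tdt\,\e^{-1}|\langle[H_I,\mathcal Y]\rangle_t|\le C_{L,\theta}/R$. Integrating $\frac d{dt}\langle\mathcal Y\rangle_t$ over $[0,T]$ and using \eqref{Theta}, we find
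\[
\int d\xi\,\theta(\xi)I(\xi)\le\frac{2\|\theta\|_\infty}L\int_{|\xi|\le L+1}d\xi\,I(\xi)+\frac{C_{L,\theta}}R .
\]

By \eqref{L2a}, $I(0)\le2I(\xi)+C\varrho^2$ on the support of $\theta$. With \eqref{bessel} we obtain $\Ls I(0)\le C\|\theta\|_\infty/L+C\varrho^2$. Now let $L\to\infty$ and then $\varrho\to0$.
\end{proof}

\subsection{Wick's rule for invariant functionals}

Let $u_1,\dots,u_4$ be Schwartz functions, $c_i=c(u_i)$ and $B_{ij}=c_i^*c_j$. Write $B_{ij}^\delta=(\Pi_\delta B_{ij})(0)$ for the spatial average of $B_{ij}$ on the scale $1/\delta$.

\begin{lemma}\label{lem:wick}
Let $\omega$ be a bounded linear functional on $\mathfrak A$ that is invariant under all $\tau_y$ and $\vartheta_s$. Then
\[
\omega(c_1^*c_2^*c_3c_4)=\lim_{\delta\to0}\omega\big(B_{23}^\delta B_{14}^\delta-B_{24}^\delta B_{13}^\delta\big).
\]
\end{lemma}

\begin{proof}
The Jordan decompositions of the real and imaginary parts of $\omega$ are unique, so their terms are invariant. We may thus assume that $\omega$ is a state. We work in its GNS representation with cyclic vector $\Omega$. Let $V(z)$, $z=(y,s)\in\R^3$, be the unitary group that implements $\tau_y\vartheta_s$ and fixes $\Omega$.

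By the mean ergodic theorem, $B_{ij}^\delta\Omega$ converges to the projection of $B_{ij}\Omega$ onto the translation invariant vectors. Since $B_{ij}$ is even, $\|[B_{ij}^\delta,A]\|\to0$ for every $A\in\mathfrak A$. Hence $B_{ij}^\delta$ converges strongly to an operator $\bar B_{ij}$ in the center of $\mathfrak A''$, which is translation invariant. It is also invariant in time: $b(s)^\flat=b^\flat$, so $b(s)-b$ is a divergence in $y$, and the spatial average of $B_{b(s)-b}$ has norm $O(\delta)$. It therefore suffices to prove that
\[
\langle c_1\Omega,D\Omega\rangle=0,\qquad D=c_2^*c_3c_4-\bar B_{23}c_4+\bar B_{24}c_3 .
\]

The vector $V(z)c_1\Omega$ solves a free Schr\"odinger equation in $z$. Its spectral measure with respect to $V$ is thus carried by a paraboloid $\Sigma\subset\R^3$. We show that the spectral measure of $D\Omega$ gives no mass to $\Sigma$.

Let $D(z)=V(z)DV(z)^*$. The function $\langle\Omega,\{D^*,D(z)\}\Omega\rangle$ is the sum of two functions of positive type. It is therefore the Fourier transform of a measure $\nu$ that dominates the spectral measure of $D\Omega$. We evaluate the anticommutator by moving all translated fields to the right of the others. This produces a finite sum of terms
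\[
\Delta_1(z)\cdots\Delta_n(z)\,\langle\psi,V(z)\psi'\rangle,\qquad1\le n\le3,
\]
where each $\Delta_i$ is the anticommutator of two fields. Each $\Delta_i$ is the Fourier transform of a finite measure $\sigma_i$ that is absolutely continuous with respect to surface measure. It lives on $\Sigma$ if the translated field is $c_3$ or $c_4$, and on $-\Sigma$ if it is $c_2^*$. Each term hence contributes to $\nu$ a convolution $\sigma_1*\lambda$ with a finite complex measure $\lambda$, and
\[
(\sigma_1*\lambda)(\Sigma)=\int\lambda(dw)\,\sigma_1(\Sigma-w).
\]

A translate of $\Sigma$ meets $-\Sigma$ in a null set, and it meets $\Sigma$ in a null set unless $w=0$. So only terms with $\sigma_1$ on $\Sigma$ matter, and these are proportional to $\lambda(\{0\})$. If $n\ge2$, then $\lambda$ contains the convolution factor $\sigma_2$ and has no atoms. If $n=1$, we collect all terms in which the translated field is $c_4$, respectively $c_3$. Then $\psi'=(B_{23}-\bar B_{23})\Omega$, respectively $\psi'=-(B_{24}-\bar B_{24})\Omega$. These vectors are orthogonal to the invariant vectors, so again $\lambda(\{0\})=0$. Thus $\nu(\Sigma)=0$.
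\end{proof}

\subsection{Factorization}

Fix a weight $G$ and $\zeta\in C_c^\infty((0,T)\times\R^2)$. For a family of operators $B(y)$ and a function $j$ of $(x,f,\alpha)$ we set
\[
\Av[B]=\e^2\int dt\,dy\,\zeta(t,\e y)\langle GB(y)\rangle_t,\qquad\Av_\infty[j]=\int dt\int dP_t\,\hat G\int dx\,\zeta(t,x)\,j .
\]
We write $F=f(x,p)$ for the Fourier multiplier obtained from $f$ by freezing $x$. Then $\Tr(bF)=(2\pi)^{-2}\int dv\,b^\flat(v)f(x,v)$.

\begin{proposition}\label{prop:fac}
For $b,b'\in\cS$,
\begin{equation}\label{fac}
\lim_N\Av[B_bB_{b'}]=\Av_\infty\big[\Tr(bF)\Tr(b'F)+\Tr\big(b(1-F)b'F\big)\big].
\end{equation}
If $b'$ is instead multiplication by $w\in\cS(\R^2)$ with $\int w=0$, then the same holds without the first summand.
\end{proposition}

\begin{proof}
The functionals $B\mapsto\Av[B]$ on the separable algebra $\mathfrak A$ are uniformly bounded. Let $\omega$ be any weak-$*$ limit point. It is translation invariant, because translating $B$ shifts $\zeta$ by $O(\e)$. It vanishes on monomials that change the particle number. On the other monomials it is invariant under $\vartheta_s$, by Lemma~\ref{lem:free} and density. So Lemma~\ref{lem:wick} applies to $\omega$.

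By \eqref{XB} and Lemma~\ref{lem:law}, $\omega(B_b)=\Av_\infty[\Tr(bF)]$. Next, \eqref{central} gives
\[
\big|\Av[(\Pi_\delta B_b)(\Pi_\delta B_{b'})]-\Av[(\Pi_{\e R}B_b)(\Pi_{\e R}B_{b'})]\big|\le C\big(\tn{\Pi B_{b^*}\Psi}+\tn{\Pi B_{b'}\Psi}+\e^2\big).
\]
The $\Ls$ of the right side vanishes by Lemma~\ref{lem:mid}. Let $\check m_R$ be the convolution kernel of the multiplier $m(q/R)$. By \eqref{XB}, $(\Pi_{\e R}B_b)(x/\e)=X_{\check m_R(x-\cdot)\otimes b^\flat}+O(\e)$. Lemma~\ref{lem:law} thus shows that the second average converges to $\Av_\infty[(\check m_R*\Tr(bF))(\check m_R*\Tr(b'F))]$. Letting $R\to\infty$, we find
\[
\lim_{\delta\to0}\omega\big((\Pi_\delta B_b)(0)(\Pi_\delta B_{b'})(0)\big)=\Av_\infty[\Tr(bF)\Tr(b'F)].
\]
Normal ordering and Lemma~\ref{lem:wick} now give \eqref{fac} with $\omega(B_bB_{b'})$ on the left, for $b,b'$ of rank one. Both sides are continuous in the trace norm, so this holds for all $b,b'\in\cS$. Since $\omega$ was an arbitrary limit point, \eqref{fac} follows.

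For the last claim put $u=m(p/M)$. Formula \eqref{fac} applies to $b'=uwu\in\cS$. Here $\Tr(uwuF)=0$, and the second trace converges boundedly as $M\to\infty$. It remains to estimate the contribution of $w-uwu$. Write $w=\bar w_1w_2$ with $|w_1|=|w_2|$, so that
\begin{equation}\label{split}
w-uwu=\big(w_1(1-u)\big)^*w_2+(w_1u)^*\,w_2(1-u).
\end{equation}
For any of the four factors $r$ in \eqref{split}, define the seminorm $|\psi|_r=\langle\psi,B_{r^*r}(y)\psi\rangle^{1/2}$. Then $|\langle\psi',B_{r^*r'}(y)\psi\rangle|\le|\psi'|_r|\psi|_{r'}$, and we use this with $\psi=\Psi_t$ and $\psi'=B_b(y)^*G^*\Psi_t$.

Apart from the norm of a single one-body term, $|\cdot|_r$ involves only one particle. Separating that particle and applying the Pauli bound to the others, we get
\[
|\psi'|_r\le\|b\|_{\Tr}|G^*\Psi_t|_r+\|rb^*\|_\HS .
\]
The fermionic part of $Z$ is $\e^2\dG(O)$ with $\|(1+p^2)O\|_\HS\le C/\e$. Since $r(1+p^2)^{-1}$ is Hilbert--Schmidt, conjugation with $G$ changes $B_{r^*r}(y)$ by at most $C\e$ in norm. Hence $|G^*\Psi_t|_r\le|\Psi_t|_r+C\sqrt\e$.

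Finally, $\e^2\int dy\,|\Psi_t|_r^2=\|w\|_1\e^2\langle\dG(d^2)\rangle_t$ for $r=w_id$ with $d\in\{1,u,1-u\}$. This is bounded, and it is $O(M^{-2})$ for $d=1-u$ by Lemma~\ref{lem:force}. Also $\|w_1(1-u)b^*\|_\HS\to0$ as $M\to\infty$. Each product in \eqref{split} contains a factor $1-u$, so $\limsup_N|\Av[B_bB_{w-uwu}]|\to0$ as $M\to\infty$.
\end{proof}

\section{Estimates on the Time Derivative}\label{sec:der}

We now pass to the limit in the terms $J_l$ of \eqref{dG}. Let $\theta\in C_c^\infty(0,T)$ be real, $\zeta(t,x)=\theta(t)\zeta_l(x)$ and $b=b_l$. We decompose $E=\Pi_{\e R}E+\Pi E+(1-\Pi_\delta)E$ and correspondingly
\[
\int dt\,\theta(t)J_l(G,t)=\int dz\,\Av\big[B_{b^z}\cdot E(\cdot+z)\big]=J^{\rm long}+J^{\rm int}+J^{\rm short}.
\]
All integrals over $z$ are dominated uniformly in $N$, because $b^z$ decreases rapidly.

\subsection{Long waves}

\begin{lemma}\label{lem:long}
For fixed $R$, $J^{\rm long}\to\Av_\infty\big[-\langle\beta_{\infty,x},\alpha\rangle\cdot(2\pi)^{-2}\int dv\,\nabla b^\flat f\big]$.
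\end{lemma}

\begin{proof}
By \eqref{soft} and the energy bound, we can replace $\Pi_{\e R}E(y+z)$ by $\e^{3/2}a(\beta_{\infty,\e y})$ at a cost $o(1)$. With a fine partition of unity we approximate $\beta_{\infty,x}$ on the support of $\zeta$, uniformly in $L^2(dk/|k|)$, by finite sums $\sum_i\zeta_i'(x)\beta_i$. For such sums, \eqref{XB} and \eqref{bz} reduce the claim to the convergence of $\langle GX_{\varphi'}\e^{3/2}a(\beta_i)\rangle_t$. This is contained in Lemma~\ref{lem:law}.
\end{proof}

\subsection{Intermediate waves}

\begin{lemma}\label{lem:int}
$\Ls|J^{\rm int}|=0$.
\end{lemma}

\begin{proof}
We commute $G$ and $B_{b^z}$ by \eqref{central} and move the symmetric multiplier $\Pi$ to the other factor. This gives
\[
|J^{\rm int}|\le\tn{E\Psi}\Big(\int dz\,\tn{\Pi\big(\zeta(t,\e\,\cdot)B_{b^z}\Psi\big)}+C\e^2\Big).
\]
Lemmas~\ref{lem:force} and \ref{lem:mid} and the reverse Fatou lemma finish the proof.
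\end{proof}

\subsection{Short waves}

\begin{lemma}\label{lem:short}
For fixed $\delta$, $J^{\rm short}\to\Av_\infty[j_\delta]$, where $j_\delta$ does not depend on $G$ and
\[
2\Re j_\delta=\frac1{(2\pi)^2}\int dv\,dv'\,\Big(1-m\big(\tfrac{v-v'}\delta\big)\Big)\sigma(v,v')\big(b^\flat(v')-b^\flat(v)\big)f(x,v)\big(1-f(x,v')\big).
\]
\end{lemma}

\begin{proof}
Let $\e\Lambda<\delta$ and insert \eqref{pull} into $(1-\Pi_\delta)E\Psi_t$. The first term tends to zero in $\tn\cdot$ by \eqref{free} and \eqref{nohard}. In the second term, the times $s>L$ contribute at most $C(\delta L)^{-1/2}$ to $\tn\cdot$, by \eqref{decay} and \eqref{LT}. On the support of $\zeta$ and for small $\e$, what remains is
\[
-i\int_0^Lds\,e^{-isH}B_{w_s}(y)\Psi_{t-\e s},\qquad w_s(y')=\int dq\,iq\,\big(1-m(q/\delta)\big)K(q,s)e^{-iq\cdot y'}.
\]
The function $w_s$ is Schwartz, independent of $N$, and of integral zero. By \eqref{LT}, $\tn{B_{w_s}\Psi}\le C$. We therefore have to evaluate
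\[
\big\langle\Psi_{t-\e s},\,e^{isH}GB_{b^z}(y)e^{-isH}\cdot B_{w_s}(y+z)\Psi_{t-\e s}\big\rangle .
\]
We apply Lemma~\ref{lem:free} to the adjoint of the conjugated operator, acting on the left vector, and use \eqref{central}. This replaces that operator by $GB_{b^z(s)}(y)$, with an error $O(\sqrt\e)$ after averaging. Shifting $t$ by $\e s$ costs $O(\e)$. Proposition~\ref{prop:fac} now applies for each $s$ and $z$. We carry out the integral over $z$ by \eqref{bz} and let $L\to\infty$. This gives $J^{\rm short}\to\Av_\infty[j_\delta]$ with
\[
j_\delta=\int_0^\infty ds\int dq\,\big(1-m(q/\delta)\big)K(q,s)\Tr\Big(e^{ish}[e^{iq\cdot y},b]e^{-ish}(1-F)e^{-iq\cdot y}F\Big).
\]
In momentum space, with $v'=v-q$, the trace equals
\[
(2\pi)^{-2}\int dv\,e^{is(|v|^2-|v'|^2)/2}\big(b^\flat(v')-b^\flat(v)\big)f(x,v)\big(1-f(x,v')\big).
\]
By \eqref{decay} and Fourier inversion, $2\Re\int_0^\infty ds\,K(q,s)e^{is\omega}=S(q,\omega)$. This proves the formula.
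\end{proof}

\subsection{The Liouville equation}

Let $w_\infty$ be defined like $w_N$ with $\eta_\infty$ in place of $\eta_N$. According to \eqref{eff}, the time derivative of $(\varphi,f)+2\Re\langle\beta,\alpha\rangle$ is
\[
\mathfrak d_{\varphi,\beta}(f,\alpha)=(v\cdot\nabla_x\varphi-\nabla U_\alpha\cdot\nabla_v\varphi,f)+(\varphi,Q(f))+2\Re\langle i|k|\beta,\alpha\rangle+\int dx\,w_\infty\rho_f .
\]
By \eqref{bounds}, this Borel function is defined almost everywhere and is integrable with respect to $dt\,dP_t$.

\begin{proposition}\label{prop:liou}
For every weight, in the sense of distributions on $(0,T)$,
\begin{equation}\label{liou}
\frac d{dt}\int dP_t\,\hat G=i\int dP_t\,\hat G\,\mathfrak d_{\varphi,\beta}.
\end{equation}
\end{proposition}

\begin{proof}
We integrate \eqref{dG} against $\theta$. The first two terms of $\dot Z_0$ converge by Lemma~\ref{lem:law}. For the third, $w_N\to w_\infty$ uniformly, and $w_\infty$ vanishes at infinity. So we may replace $w_N$ by a function $w\in C_c^\infty(\R^2)$ with a small uniform error. By the bound on the kinetic energy,
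\[
\Big\|\Big(\frac1N\sum_jw(x_j)-X_{w\otimes m(\cdot/M)}\Big)\Psi_t\Big\|\le\frac CM+C_M\e ,
\]
and Lemma~\ref{lem:law} applies again.

Since $G^*$ is a weight with classical counterpart $\overline{\hat G}$, the sum $J_l(G)+\overline{J_l(G^*)}$ retains twice the real part of the functions inside $\Av_\infty$. Lemma~\ref{lem:long} thus produces $-(\nabla U_\alpha^R\cdot\nabla_v\varphi,f)$. Lemma~\ref{lem:short} produces $(\varphi,Q(f))$, with $\sigma$ multiplied by $1-m((v-v')/\delta)$. Now let $R\to\infty$ and $\delta\to0$. The intermediate term disappears by Lemma~\ref{lem:int}. The other two converge by \eqref{bounds} and by the local integrability of $|v-v'|^{-1}$ in $\R^2$.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and \ref{thm2}}\label{sec:proof}

We use the superposition principle of Ambrosio and Trevisan \cite[Theorem~7.1]{AT}, which states the following. Let $\nu_t$ be a weakly continuous family of probability measures on $\R^\infty$. Let $c=(c^n)$ be a Borel vector field with $\int_0^Tdt\int d\nu_t\,|c^n|<\infty$ for each $n$. Suppose that $\frac d{dt}\int u\,d\nu_t=\int c\cdot\nabla u\,d\nu_t$ for all smooth cylindrical functions $u$ with bounded derivatives. Then there is a probability measure on $C([0,T];\R^\infty)$ with time marginals $\nu_t$, concentrated on curves whose coordinates are absolutely continuous and satisfy $\dot\xi^n=c^n(\xi)$ for almost every $t$.

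\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose countable families of real functions $\varphi_n\in C_c^\infty(\R^2)\otimes C_c^\infty(\R^2)$ and of functions $\beta_n$ whose real spans are dense in the respective spaces of test functions. The coordinates $(\varphi_n,f)$ and $2\Re\langle\beta_n,\alpha\rangle$ define an injective Borel map into $\R^\infty$. Let $\nu_t$ be the image of $P_t$. Let $c$ have the components $\mathfrak d_{\varphi_n,0}$ and $\mathfrak d_{0,\beta_n}$ where these are defined, and set $c=0$ elsewhere.

Since $\mathfrak d_{\varphi,\beta}$ is real linear in $(\varphi,\beta)$, \eqref{liou} is the continuity equation tested against exponentials. Fourier inversion and a cutoff extend it to smooth cylindrical functions. Weak continuity follows from Lemma~\ref{lem:law}. We therefore obtain a measure $\mathbf P$ on curves with marginals $\nu_t$.

By Fubini's theorem and \eqref{bounds}, $\mathbf P$-almost every curve is represented at almost every time by a pair $(f_t,\alpha_t)$, has the integrability required of a weak solution, and satisfies \eqref{eff} against the chosen test functions. By density it satisfies \eqref{eff} in the sense of distributions. The constraints on $f$ define a weak-$*$ compact set, so $f_t$ is defined and satisfies them at every time. The linear equation for $\alpha$ shows that $\alpha_t$ is a continuous curve in $L^2_{\rm loc}(\R^3\setminus\{0\})$. Thus $\mathbf P$ is concentrated on weak solutions, and \eqref{conv} follows from Lemma~\ref{lem:law} and density.
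\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By \eqref{init}, every measure $\mathbf P$ from Theorem~\ref{thm1} is concentrated on weak solutions with initial datum $(f_0,\alpha_0)$. In particular such a solution exists on every $[0,T]$. By Proposition~\ref{prop:uniq} it is unique. So all limit points coincide, and the whole sequence converges. The last claim follows from the convergence of moments in Lemma~\ref{lem:law}.
\end{proof}

\appendix
\section{Appendix: Uniqueness for the Effective Equations}

\begin{proposition}\label{prop:uniq}
Let $\chi_1(0)=0$, $f_0\in BV(\R^4)$ and $|k|^{1/2}\alpha_0\in L^2$. Then \eqref{eff} has at most one weak solution on $[0,T]$ with initial datum $(f_0,\alpha_0)$.
\end{proposition}

\begin{proof}
In this case $\eta_\infty$ has compact support. Duhamel's formula for $\alpha$ shows that $\nabla U_{\alpha_t}$ is bounded and Lipschitz, uniformly on $[0,T]$. For two solutions it gives
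\begin{equation}\label{dU}
\|\nabla U_{\alpha_t}-\nabla U_{\alpha'_t}\|_\infty\le C\int_0^tds\,\|f_s-f'_s\|_1 .
\end{equation}
The backward characteristics $\Xi_{s,t}$ are Lipschitz and preserve Lebesgue measure, and
\begin{equation}\label{mild}
f_t=f_0\circ\Xi_{0,t}+\int_0^tds\,Q(f_s)\circ\Xi_{s,t}.
\end{equation}

For $u\in L^1(\R^4)$ let $\varpi_u(\lambda)=\sup_{|w|\le\lambda}\|u(\cdot+w)-u\|_1$. If $\Xi$ and $\Xi'$ preserve the measure and $\sup|\Xi-\Xi'|\le\lambda$, then
\begin{equation}\label{mod}
\|u\circ\Xi-u\circ\Xi'\|_1\le C\varpi_u(\lambda).
\end{equation}
Indeed, the mollification $u_\lambda$ on the scale $\lambda$ satisfies $\|u-u_\lambda\|_1\le\varpi_u(\lambda)$, and for $|z-z'|\le\lambda$ we have
\[
|u_\lambda(z)-u_\lambda(z')|\le C\lambda^{-4}\int_{|w|\le2\lambda}dw\,|u(z+w)-u(z)|.
\]
In particular, $\varpi_{u\circ\Xi_{s,t}}\le C\varpi_u$.

The integrals of $\sigma$ over either variable are bounded. Hence $\|Q(f)-Q(f')\|_1\le C\|f-f'\|_1$ for functions with values in $[0,1]$. We also need
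\begin{equation}\label{shift}
\sup_v\int dv'\,|\sigma(v+w,v'+w)-\sigma(v,v')|\le C|w| .
\end{equation}
Since $\gamma(n)/n_3$ is smooth, \eqref{Sform} shows that $S(q,\cdot)$ is absolutely continuous, with $|q||\partial_\omega S|\le C(\omega^2-|q|^2)^{-1/2}$ for $|q|<\omega\le\kappa$. Write $v-v'=q=\varrho e$ with $|e|=1$. Then $\omega=v\cdot q-|q|^2/2=\varrho c$ with $c=v\cdot e-\varrho/2$, and
\[
\int dq\,|q||\partial_\omega S|\le C\int_{S^1}de\int_0^\kappa d\varrho\,\frac{1_{c>1}}{\sqrt{c^2-1}}\le C
\]
uniformly in $v$. This proves \eqref{shift}.

It follows that $\varpi_{Q(f)}(\lambda)\le C(\varpi_f(\lambda)+\lambda)$. By \eqref{mild}, the assumption $f_0\in BV$ and Gronwall's lemma, we get $\varpi_{f_t}(\lambda)+\varpi_{Q(f_t)}(\lambda)\le C\lambda$ on $[0,T]$.

For two solutions, \eqref{dU} gives $\sup|\Xi_{s,t}-\Xi'_{s,t}|\le C\int_0^tds'\,\|f_{s'}-f'_{s'}\|_1$. Then \eqref{mild}, \eqref{mod} and the Lipschitz bound on $Q$ yield $\|f_t-f'_t\|_1\le C\int_0^tds\,\|f_s-f'_s\|_1$. Hence $f=f'$, and therefore $\alpha=\alpha'$.
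\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} L.~Ambrosio and D.~Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7 (2014).
\bibitem{AF} Z.~Ammari and M.~Falconi, Wigner measures approach to the classical limit of the Nelson model: convergence of dynamics and ground state energy. \emph{J. Stat. Phys.} 157 (2014).
\bibitem{AL} Z.~Ammari and Q.~Liard, On uniqueness of measure-valued solutions to Liouville's equation of Hamiltonian PDEs. \emph{Discrete Contin. Dyn. Syst.} 38 (2018).
\bibitem{BCEP} D.~Benedetto, F.~Castella, R.~Esposito, and M.~Pulvirenti, From the $N$-body Schr\"odinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime. \emph{Commun. Math. Phys.} 277 (2008).
\bibitem{BPS} N.~Benedikter, M.~Porta, and B.~Schlein, Mean-field evolution of fermionic systems. \emph{Commun. Math. Phys.} 331 (2014).
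\bibitem{CC} E.~C\'ardenas and T.~Chen, Quantum Boltzmann dynamics and bosonized particle-hole interactions in fermion gases. arXiv:2306.03300.
\bibitem{CR} T.~Chen and I.~Rodnianski, Boltzmann limit for a homogeneous Fermi gas with dynamical Hartree--Fock interactions in a random medium. arXiv:0910.2786.
\bibitem{CS} T.~Chen and I.~Sasaki, Boltzmann limit and quasifreeness for a homogenous Fermi gas in a weakly disordered random medium. arXiv:0711.0959.
\bibitem{CH} X.~Chen and J.~Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics. arXiv:2312.08239.
\bibitem{Ch} M.\,R.~Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators. \emph{Commun. Math. Phys.} 405 (2024).
\bibitem{Da} E.\,B.~Davies, Markovian master equations. \emph{Commun. Math. Phys.} 39 (1974).
\bibitem{DL} F.\,J.~Dyson and A.~Lenard, Stability of matter I. \emph{J. Math. Phys.} 8 (1967).
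\bibitem{Er} L.~Erd\H os, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field. \emph{J. Stat. Phys.} 107 (2002).
\bibitem{ESY} L.~Erd\H os, M.~Salmhofer, and H.-T.~Yau, On the quantum Boltzmann equation. \emph{J. Stat. Phys.} 116 (2004).
\bibitem{Gl} M.~Gluza, C.~Krumnow, M.~Friesdorf, C.~Gogolin, and J.~Eisert, Equilibration via Gaussification in fermionic lattice systems. \emph{Phys. Rev. Lett.} 117 (2016).
\bibitem{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, and R.~Sentis, Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).
\bibitem{GM} F.~Golse and J.~M\"oller, Quantum velocity averaging (or not\dots) in the semiclassical regime. arXiv:2503.09924.
\bibitem{GPV} M.\,Z.~Guo, G.\,C.~Papanicolaou, and S.\,R.\,S.~Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Commun. Math. Phys.} 118 (1988).
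\bibitem{HL} T.\,G.~Ho and L.\,J.~Landau, Fermi gas on a lattice in the van Hove limit. \emph{J. Stat. Phys.} 87 (1997).
\bibitem{Hu} N.\,M.~Hugenholtz, Derivation of the Boltzmann equation for a Fermi gas. \emph{J. Stat. Phys.} 32 (1983).
\bibitem{LR} O.\,E.~Lanford and D.\,W.~Robinson, Approach to equilibrium of free quantum systems. \emph{Commun. Math. Phys.} 24 (1972).
\bibitem{Le} N.~Leopold, Derivation of the Maxwell--Schr\"odinger and Vlasov--Maxwell equations from non-relativistic QED. arXiv:2411.07085.
\bibitem{LP} N.~Leopold and S.~Petrat, Mean-field dynamics for the Nelson model with fermions. \emph{Ann. H. Poincar\'e} 20 (2019), arXiv:1807.06781.
\bibitem{MNST} P.\,S.~Madsen, P.\,T.~Nam, H.~Spohn, and M.-B.~Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas. arXiv:2605.13499.
\bibitem{MRS} P.\,A.~Markowich, C.\,A.~Ringhofer, and C.~Schmeiser, \emph{Semiconductor Equations} (Springer, 1990).
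\bibitem{NS} H.~Narnhofer and G.\,L.~Sewell, Vlasov hydrodynamics of a quantum mechanical model. \emph{Commun. Math. Phys.} 79 (1981).
\bibitem{Sp} H.~Spohn, On the Vlasov hierarchy. \emph{Math. Methods Appl. Sci.} 3 (1981).
\end{thebibliography}
\end{document}
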